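\documentclass{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rlp}{\rho_{\mathrm{LP}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\collapse}{\mathrm{NP}\subseteq\mathrm{SUBEXP}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Approximation Thresholds for Precedence-constrained Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We identify the best possible approximation ratio for three precedence-constrained scheduling problems on identical machines, assuming that NP has no subexponential-time algorithms.
For the makespan of malleable jobs with preemption, we give a formula for this ratio for \emph{every} family of concave processing functions. The algorithm of Makarychev and Panigrahi always attains it.
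For the weighted completion time of unit jobs, no efficient algorithm estimates the optimum better than the time-indexed linear program, and the integrality gap of this program lies between $2.09$ and $2.32$. In particular, the factor $2$ known for one machine cannot be achieved on parallel machines.
With a uniform communication delay and any fixed number $m$ of machines, the best ratio is exactly $m$, which is obtained by running all jobs on one machine.
The three lower bounds come from one hardness theorem for layered graphs.
\end{abstract}

\section{Introduction}

Graham~\cite{Graham} showed in 1966 that list scheduling is a $2$-approximation for the makespan of precedence-constrained jobs on identical machines. Svensson~\cite{Svensson} proved that this factor is optimal under a variant of the Unique Games Conjecture due to Bansal and Khot~\cite{BK}. Much less is known when a job can use several machines, when the objective is the weighted completion time, or when communication between machines takes time. We study these three settings.

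In all of them, the input has $m$ machines and a set $J$ of $n$ jobs with a partial order $\prec$. If $i\prec j$, then $j$ cannot start until $i$ is complete. In the {\em generalized precedence-constrained scheduling} ({\sc GPS}) problem of Makarychev and Panigrahi~\cite{MP}, jobs are {\em malleable}. Job $j$ has a size $s_j$ and a {\em processing function} $p_j$, and it progresses at rate $p_j(z)$ while it holds $z$ machines. Allocations may be fractional and may change at any time, as long as they sum to at most $m$. The objective is the makespan. The algorithm {\sc GPSAlgo} of~\cite{MP} has ratio $2+\epsilon$ for concave functions, and ratio $1+\epsilon$ if $p_j(z)=c_jz^\gamma$ with the same exponent $\gamma$ for all jobs. This leaves open what can be achieved between these extremes, for instance with two different exponents.

\head{Processing Functions.}
Let $\F$ be any nonempty family of non-decreasing concave functions on $[0,\infty)$ that vanish at $0$ and are positive elsewhere. We write {\sc GPS}$(\F)$ for the problem in which every $p_j$ belongs to $\F$. Define $g$ and $\rho(\F)$ by
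\begin{equation}\label{eq:rho}
g(a)=\inf_{p\in\F,\;b>0}\frac{p(ab)}{p(b)},
\qquad\qquad
\frac1{\rho(\F)}=\max_{0\le\lambda\le1}\;\inf_{a>0}\;g(a)\Big(\lambda+\frac{1-\lambda}{a}\Big).
\end{equation}
The maximum exists because an infimum of linear functions is upper semicontinuous. Since $g(1)=1$ and $g(a)\ge\min\{1,a\}$, we have $1\le\rho(\F)\le2$.

\head{Completion times and delays.}
The other two problems have ordinary jobs of unit length. In $P|\mathrm{prec},p_j=1|\sum w_jC_j$, we minimize a nonnegatively weighted sum of completion times. We write $\rlp$ for the integrality gap of its time-indexed relaxation (Section~\ref{sec:lp}), that is, the supremum of $\OPT/\LP$ over all instances. In the {\em communication delay} problem, the input includes an integer $c$. If $i\prec j$ and the two jobs run on different machines, then $j$ starts at least $c$ time units after $i$ completes. Each job is run once, and we minimize the makespan.

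\head{Our Results.}
Let $\mathrm{SUBEXP}=\bigcap_{\epsilon>0}\mathrm{DTIME}(2^{n^\epsilon})$. Our lower bounds assume $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$, which follows from the Exponential Time Hypothesis. They hold even for estimating the optimal value. The first result determines the approximability of {\sc GPS} for every family of processing functions.

\begin{theorem}\label{thm:gps}
For every family $\F$ and every $\epsilon>0$, {\sc GPSAlgo} is a $(\rho(\F)+\epsilon)$-approximation for {\sc GPS}$(\F)$. No polynomial-time algorithm has ratio $\rho(\F)-\epsilon$ unless $\collapse$.
\end{theorem}

Below, $D(\gamma\|\mu)=\gamma\ln\frac\gamma\mu+(1-\gamma)\ln\frac{1-\gamma}{1-\mu}$.

\begin{corollary}\label{cor:power}
(a) If $\F$ consists of power functions with smallest exponent $\gamma_1$ and largest exponent $\gamma_2$, then $\ln\rho(\F)=\min_{\mu\in[0,1]}\max_{i}D(\gamma_i\|\mu)$.
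(b) $\rho(\F)=1$ if and only if $\F$ consists of power functions with a common exponent.
(c) $\rho(\F)=2$ if $\F$ contains a bounded function with finite slope at $0$.
\end{corollary}

The quantity in (a) is the Shannon capacity, in nats, of the binary channel that outputs $1$ with probability $\gamma_i$ on input $i$~\cite{CT}. For example, a mixture of linear and square-root jobs has threshold exactly $5/4$. By (b), the approximation scheme of~\cite{MP} extends to no other family. By (c), Amdahl's law has threshold $2$.

For weighted completion time, the factor $2$ is achievable on one machine~\cite{HSSW} and is optimal there under the conjecture of~\cite{BK}. To our knowledge, no larger lower bound was known for parallel machines. The best upper bound for unit jobs was $1+\sqrt2$, due to Li~\cite{Li}. We improve both bounds and show that the linear program is an optimal estimator.

\begin{theorem}\label{thm:wc}
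For every $\epsilon>0$, no polynomial-time algorithm approximates $P|\mathrm{prec},p_j=1|\sum w_jC_j$ within $\rlp-\epsilon$ unless $\collapse$. Moreover,
\[
2.09<\rlp\le 2.32 ,
\]
and there is a deterministic polynomial-time $2.32$-approximation algorithm. Hardness within $2.09$ also holds when preemption is allowed.
\end{theorem}

Thus $\rlp$ is the exact threshold for estimating the optimal cost. We do not determine its numerical value, and we do not know whether a schedule of cost at most $(\rlp+\epsilon)\LP$ can always be found efficiently.

Communication overhead is one of the reasons for modeling speedup by a concave function. Our last result shows that when this overhead is modeled explicitly, it is hard to tell perfect speedup from no speedup.

\begin{theorem}\label{thm:delay}
Fix $m\ge2$ and $\epsilon\in(0,1)$. Unless $\collapse$, no polynomial-time algorithm distinguishes instances of the communication delay problem with makespan at most $(1+\epsilon)n/m$ on $m$ machines from instances with makespan at least $(1-\epsilon)n$ on any number of machines.
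\end{theorem}

Using a single machine is an $m$-approximation, so the threshold is exactly $m$ for every fixed $m$. In particular, no constant ratio is possible when $m$ is part of the input or unlimited. This answers, under our assumption, a question highlighted in~\cite{SW,DKRTZ}.

\head{Our Techniques.}
All three lower bounds use precedence graphs with a constant number of layers. In the YES case, the vertices have hidden labels in $\{0,1\}^r$. The labels are nearly uniform in each layer and never decrease along arcs. In the NO case, any two sizable sets in consecutive layers are joined by an arc, so a schedule must essentially finish one layer before it starts the next. Comparing a pipelined schedule with a layer-by-layer one is the approach of Svensson~\cite{Svensson} and of Bazzi and Norouzi-Fard~\cite{BN}. The latter authors conjectured that these two cases are NP-hard to distinguish, with totally ordered labels.

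We derive the hardness of this problem from a theorem of Khot and Saket~\cite{KS} on vertex expansion in bipartite graphs. Their YES case hides only one tiny set. We take tuples long enough to meet that set with probability about $1/2$, which produces a balanced hidden bit. The main step is a covering lemma for the NO case: a random tuple, together with the neighborhoods of \emph{constantly many} random vertices, contains a member of any dense family of slightly shorter tuples. We prove it by rejection sampling with an entropy budget.

In the YES case, different label classes can follow different schedules, and the machines see only the average load. This turns fractional solutions into real schedules and gives Theorems~\ref{thm:gps} and~\ref{thm:wc}. Theorem~\ref{thm:delay} uses the partial order on the labels. Classes of equal Hamming weight have no arcs between them, so $r$ rounds of communication suffice for $2^r$ classes.

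\head{Related Work.}
Concave processing functions go back to Prasanna and Musicus~\cite{PM}. Without preemption, Jansen and Zhang~\cite{JZ} obtained the ratio $3.292$, which Jansen and Ohnesorge~\cite{JO} recently improved to $2.8027$. For weighted completion time with arbitrary job lengths, Li~\cite{Li} obtained $2+2\ln2+\epsilon$. Our lower bound of $2.09$ applies to that problem too.

For a uniform delay, Davies {\em et al.}~\cite{DKRTZ} gave an $O(\log c\log m)$-approximation, and Kulkarni {\em et al.}~\cite{KLTY} gave a quasi-polynomial approximation scheme for constant $m$ and $c$. In Theorem~\ref{thm:delay}, $c$ grows with the instance. Super-constant hardness was known for non-uniform delays~\cite{DKRSTZ,GRT}.

The theorem of Khot and Saket builds on Khot's quasi-random PCP~\cite{Khot}. Amb\"uhl, Mastrolilli and Svensson~\cite{AMS} used that PCP to rule out an approximation scheme for weighted completion time on one machine. General conversions of integrality gaps into hardness results were developed under the Unique Games Conjecture by Raghavendra~\cite{Rag} and Kumar {\em et al.}~\cite{KMTV}. Our covering lemma draws on two known ideas: charging rejection sampling to relative entropy~\cite{HJMR}, and steering a random sequence into a dense set one coordinate at a time~\cite{EMM}.

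\section{Linear Programs}\label{sec:lp}

For {\sc GPS} we use the relaxation of~\cite{MP}, in the simplified form obtained there.

\begin{fact}[{\cite[Sections 2 and 3]{MP}}]\label{fact:lp}
For every $\epsilon>0$, one can compute in polynomial time a number $T\le(1+\epsilon)\OPT$, allocations $b_j\in(0,m]$, and durations $y_j$ such that
\[
\sum_{j\in C}y_j\le T\ \text{ for every chain }C,\qquad
\sum_{j\in J}b_jy_j\le mT,\qquad
y_j\,p_j(b_j)=s_j\ \text{ for every job }j.
\]
\end{fact}

For unit jobs, slot $t$ is the interval $[t-1,t]$. Rounding start times down shows that non-preemptive schedules may be assumed to use these slots. The time-indexed relaxation has a variable $x_{jt}\ge0$ for each job $j$ and slot $t\in\{1,\dots,n\}$:
\begin{align}
\nonumber \textbf{minimize}\quad &\textstyle\sum_j w_j\sum_t t\,x_{jt}\quad\textbf{subject to}\\
\textstyle\sum_t x_{jt}&=1 &&\text{for every job } j,\label{lp1}\\
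\textstyle\sum_j x_{jt}&\le m &&\text{for every slot } t,\label{lp2}\\
\textstyle\sum_{t'\le t}x_{jt'}&\le\textstyle\sum_{t'<t}x_{it'} &&\text{for all } i\prec j\text{ and all } t.\label{lp3}
\end{align}
For $\alpha\in[0,1)$, the $\alpha$-point of $j$ is $T_j(\alpha)=\min\{t:\sum_{t'\le t}x_{jt'}>\alpha\}$. It is non-decreasing in $\alpha$, and its mean over a uniform $\alpha$ is $\bar C_j=\sum_t t\,x_{jt}$. By (\ref{lp3}),
\begin{equation}\label{eq:alpha}
T_j(\alpha)\ge T_i(\alpha)+1\qquad\text{whenever } i\prec j .
\end{equation}

\section{Algorithm for Makespan}

{\sc GPSAlgo} starts from the solution in Fact~\ref{fact:lp}. Let $\Lambda$ be the current set of unfinished jobs whose predecessors are complete. The algorithm gives $ab_j$ machines to each $j\in\Lambda$, where $a=m/\sum_{j\in\Lambda}b_j$. Our analysis reweights the potential function of~\cite{MP}.

\begin{lemma}\label{lem:gps}
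The makespan of {\sc GPSAlgo} is at most $\rho(\F)\,T$.
\end{lemma}
\begin{proof}
Start from the last job to finish, and repeatedly move to the predecessor that finishes last. This gives a chain $C$ that has a job in $\Lambda$ at all times. Let $y_j(t)$ be the remaining size of $j$ at time $t$, divided by $p_j(b_j)$. Let $\lambda$ attain the maximum in (\ref{eq:rho}), and put
\[
\Phi(t)=\lambda\sum_{j\in C}y_j(t)+\frac{1-\lambda}{m}\sum_{j\in J}b_jy_j(t).
\]
Then $\Phi(0)\le T$ and $\Phi\ge0$. For $j\in\Lambda$, the value $y_j(t)$ falls at rate $p_j(ab_j)/p_j(b_j)\ge g(a)$. Since $\sum_{j\in\Lambda}b_j=m/a$, the potential falls at rate at least $g(a)(\lambda+(1-\lambda)/a)\ge1/\rho(\F)$.
\end{proof}

\section{Analysis for Power Functions}

\begin{proof}[Proof of Corollary~\ref{cor:power}]
(a) Here $g(a)=\min_i a^{\gamma_i}$. Put $\mu=1-\lambda$. For $\gamma,\mu\in(0,1)$, the weighted AM--GM inequality gives
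\[
(1-\mu)a^\gamma+\mu a^{\gamma-1}\ \ge\ \Big(\frac{1-\mu}{1-\gamma}\Big)^{1-\gamma}\Big(\frac\mu\gamma\Big)^{\gamma}=e^{-D(\gamma\|\mu)},
\]
with equality at $a=\mu(1-\gamma)/((1-\mu)\gamma)$. If $\gamma$ or $\mu$ is $0$ or $1$, the infimum over $a$ is still $e^{-D(\gamma\|\mu)}$, by inspection. Substituting into (\ref{eq:rho}) proves (a).

(b) One direction follows from (a). Conversely, let $\rho(\F)=1$. Then for some $\lambda$ we have $p(ab)\ge p(b)\,a/(\lambda a+1-\lambda)$ for all $p\in\F$ and $a,b>0$. Equality holds at $a=1$, so the one-sided derivatives satisfy $bp'_-(b)\le(1-\lambda)p(b)\le bp'_+(b)$. Concavity gives $p'_+\le p'_-$. Hence $bp'(b)=(1-\lambda)p(b)$, and $p$ is a power function with exponent $1-\lambda$.

(c) For such a function, $p(ab)/p(b)$ tends to $a$ as $b\to0$ and to $1$ as $b\to\infty$. So $g(a)=\min\{1,a\}$, and the infimum in (\ref{eq:rho}) is $\min\{\lambda,1-\lambda\}$.
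\end{proof}

\section{Algorithm for Completion Times}

We solve (\ref{lp1})--(\ref{lp3}) and use list scheduling in the order of the LP completion times, as in~\cite{HSSW}. A job is {\em available} in slot $t$ if it has not run before slot $t$ and all its predecessors have. In each slot we run the $m$ available jobs with the smallest values $\bar C_j$, or all available jobs if there are fewer. The next lemma proves the upper bounds in Theorem~\ref{thm:wc}. Its proof extends Graham's argument by tracing back a chain from every job that causes a delay.

\begin{lemma}
Every job $j^*$ completes by time $2.32\,\bar C_{j^*}$.
\end{lemma}
\begin{proof}
Suppose $j^*$ runs in slot $C$. For $t=C,C-1,\dots,1$ we define a set $F_t$ of jobs available in slot $t$, starting with $F_C=\{j^*\}$. Slot $t$ is {\em free} if all of $F_t$ runs in it, and {\em full} otherwise. A full slot runs $m$ jobs, and we call them {\em counted}. To form $F_{t-1}$, take $F_t$ together with the jobs counted in slot $t$, if any. Keep each of these jobs that was available in slot $t-1$. Replace each of the others by one of its predecessors that runs in slot $t-1$.

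Let $\mu_t=\max_{j\in F_t}\bar C_j$. A job counted in slot $t$ has $\bar C_j\le\mu_t$, because it was preferred to a job of $F_t$. Hence $\mu_{t-1}\le\mu_t$. If slot $t-1$ is free, then no job was kept, since a kept job does not run in that slot. In this case $\mu_{t-1}\le\mu_t-1$ by (\ref{eq:alpha}).

Suppose that $D$ of the slots before $C$ are free and $W$ are full, so that $C=D+W+1$. Consider a job $j$ counted in a slot that has $u$ free slots before it. Its successive replacements include a chain of $u$ predecessors, so $T_j(\alpha)\ge u+1$ for all $\alpha$. Also $\bar C_j\le\bar C_{j^*}-(D-u)$. The same chain argument gives $\bar C_{j^*}\ge D+1$, so the number $a=\bar C_{j^*}-D-\frac12$ is positive. Let $Z_j$ be the random variable with density $x_{jt}$ on slot $t$. We have shown that
\[
Z_j\ge u\qquad\text{and}\qquad \E Z_j=\bar C_j-\tfrac12\le u+a .
\]
Put $H=D+5a/2$ and define a price
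\[
y(t)=\frac{\max\{H-t,0\}}{H-a-\min\{t,D\}}.
\]
For $t\ge u$ we have $y(t)\ge(H-t)/(H-a-u)$. Therefore $\E\,y(Z_j)\ge1$ for each of the $mW$ counted jobs. By (\ref{lp2}), the densities of the $Z_j$ sum to at most $m$, so
\[
W\le\int_0^\infty y(t)\,dt=D+a\ln\Big(1+\frac{2D}{3a}\Big)+\frac{25a}{12}.
\]
The tangent to the logarithm at $25/12$ gives $a\ln(1+2D/(3a))\le0.32D+0.22a$. Thus $W+D\le2.32(D+a)$, and $C\le2.32(\bar C_{j^*}-\frac12)+1\le2.32\,\bar C_{j^*}$.
\end{proof}

\section{Layered Graphs}

A {\em layered graph} has vertex layers $L_1,\dots,L_k$, and every arc goes from a layer to the next one. The {\em density} of a subset of a finite set is its relative size. We say that the graph is
\begin{itemize}
\item {\em $(r,\delta)$-split} if there is a labeling $\theta$ of the vertices by $\{0,1\}^r$ such that $\theta(u)\le\theta(v)$ coordinatewise for every arc $(u,v)$, and each label has density at most $(1+\delta)2^{-r}$ in each layer;
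\item {\em $\delta$-mixing} if any two sets of density at least $\delta$ in consecutive layers are joined by an arc.
\end{itemize}
Both properties are preserved if all vertices of a layer are replaced by the same number of copies. The vertices with a given label form a {\em class}. Reading labels as binary numbers, we index the classes by $q\in\{0,\dots,2^r-1\}$. The index never decreases along an arc.

\begin{theorem}\label{thm:layers}
Fix $k$, $r$ and $\delta\in(0,1/2)$. Unless $\collapse$, no polynomial-time algorithm distinguishes $(r,\delta)$-split graphs from $\delta$-mixing graphs, even among graphs with $k$ layers of equal size.
\end{theorem}

We use one external hardness result. In a bipartite graph with sides $V$ and $U$, we call the vertices of $V$ {\em points} and those of $U$ {\em hubs}. We write $\Gamma(\cdot)$ for the neighborhood of a set, or of the entries of a tuple.

\begin{theorem}[Khot and Saket~\cite{KS}]\label{thm:ks}
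For all constants $\epsilon,\tau,\gamma>0$ there are a constant $\beta>0$ and a deterministic reduction, running in time $2^{O(n^\epsilon)}$, that maps SAT instances of size $n$ to bipartite graphs as follows. If the instance is satisfiable, then some $S\subseteq V$ of density at least $\beta$ has $|\Gamma(S)|\le\gamma|U|$. Otherwise, every $S\subseteq V$ of density at least $\tau\beta$ has $|\Gamma(S)|\ge(1-\gamma)|U|$.
\end{theorem}

The next lemma is the main step. The key feature is that the number $h$ of hubs does not depend on the length $\ell$ of the tuples.

\begin{lemma}[Covering]\label{lem:cover}
For every $\eta\in(0,1/2)$ there are integers $h,\ell_0$ and a number $\tau>0$ with the following property. Let $\ell\ge\ell_0$, and suppose that $|\Gamma(S)|\ge|U|/2$ for every $S\subseteq V$ of density at least $\tau/\ell$. Let $B\subseteq V^\ell$ have density at least $\eta$. Choose $X'\in V^{\ell+\lceil\eta\ell\rceil}$ and $H\in U^h$ independently and uniformly. Then, with probability at least $1-\eta$, there is a tuple in $B$ each of whose entries occurs in $X'$ or lies in $\Gamma(H)$.
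\end{lemma}
\begin{proof}
Put
\[
\xi=\tau=\frac{\eta^2}{10},\quad C=\frac{\ln(1/\eta)}{\ln(1+\xi)},\quad K=\Big\lceil\frac{10C}{\eta}\Big\rceil,\quad b=\lceil\log_2K\rceil,\quad h=Kb,\quad \ell_0=\Big\lceil\frac C\xi\Big\rceil .
\]
For a prefix $x$, let $f(x)$ be the fraction of its extensions to length $\ell$ that lie in $B$. If $x$ has length less than $\ell$ and $f(x)>0$, define
\[
R_x(v)=\frac{f(xv)}{f(x)},\qquad e_x(v)=\frac{\max\{R_x(v)-1-\xi,\,0\}}{|V|},\qquad |e_x|=\sum_{v\in V}e_x(v).
\]
The mean of $R_x$ over $V$ is $1$, and so $|e_x|<1$.

{\em The ideal process.} We build a tuple from left to right. At prefix $x$, with probability $|e_x|$ we take a {\em special} step, which appends $v$ with probability $e_x(v)/|e_x|$. Otherwise we read fresh uniform points until one is accepted, and we append it. A point $v$ is accepted with probability $\min\{R_x(v),1+\xi\}/(1+\xi)$. Overall, $v$ is appended with probability $R_x(v)/|V|$, so the final tuple is uniform in $B$.

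By convexity, $R\ln R-R+1\ge\ln(1+\xi)\max\{R-1-\xi,0\}$ for all $R\ge0$. Hence $|e_x|\ln(1+\xi)$ is at most the expectation of $\ln(f(xv)/f(x))$ for the appended point $v$. These logarithms telescope to $\ln(1/f(\emptyset))\le\ln(1/\eta)$. So the expected number of special steps is
\begin{equation}\label{eq:special}
\E\sum_x|e_x|\le C,
\end{equation}
where the sum is over the $\ell$ prefixes at which a step is taken.

Each point read at $x$ is accepted with probability $(1-|e_x|)/(1+\xi)$. The expected number of rejections at $x$ is therefore $(1+\xi)-(1-|e_x|)=\xi+|e_x|$. Call a run {\em within budget} if it has at most $\eta\ell$ rejections and at most $K$ special steps. By Markov's inequality, the ideal process exceeds its budget with probability at most
\[
\frac{\xi\ell+C}{\eta\ell}+\frac CK\le\frac{3\eta}{10}.
\]

{\em The real process.} A {\em state} consists of the prefix, the number of rejections so far, and the number of special steps so far. The real process differs from the ideal one only in special steps. In such a step it reads $b$ fresh uniform hubs and appends the neighbor of these hubs that leads to the state of largest value. The {\em value} $W(\sigma)$ of a state $\sigma$ is the probability that the real process, started at $\sigma$, reaches a tuple in $B$ within budget. This is well defined by backward induction on the length of the prefix. The process fails if the hubs have no neighbor, or if it reaches a prefix with $f=0$.

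A successful run reads at most $\ell+\eta\ell$ points and at most $h$ hubs, which we may take from $X'$ and $H$ in order. It therefore suffices to show that the initial state has value at least $1-\eta$.

{\em Comparison.} Fix a state $\sigma$ with prefix $x$ of length less than $\ell$ and $f(x)>0$. Let $W_v$ be the value reached when a special step appends $v$. Let $S$ consist of $\lceil\tau|V|/\ell\rceil$ points with the largest $W_v$, and let $w=\min_{v\in S}W_v$. One of the $b$ hubs has a neighbor in $S$ with probability at least $1-2^{-b}$. So a real special step has expected value at least $w-2^{-b}$.

On the other hand, fewer than $\tau|V|/\ell$ points have $W_v>w$, and each point has $e_x(v)\le1/(f(x)|V|)$. Hence $\sum_ve_x(v)W_v\le|e_x|\,w+\tau/(\ell f(x))$. If $\sigma'$ is the state after one \emph{ideal} step from $\sigma$, we conclude that
\begin{equation}\label{eq:compare}
W(\sigma)\ge\E\,W(\sigma')-2^{-b}|e_x|-\frac{\tau}{\ell f(x)}.
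\end{equation}
The ideal process visits a prefix $x$ of length $i$ with probability $f(x)|V|^{-i}/f(\emptyset)$. Thus $\E[1/f(x)]\le1/\eta$ at every step. Now sum (\ref{eq:compare}) along the ideal process and use (\ref{eq:special}). The initial state has value at least
\[
1-\frac{3\eta}{10}-2^{-b}C-\frac\tau\eta\ \ge\ 1-\eta.\qedhere
\]
\end{proof}

The {\em product} of two layered graphs has layers $L_i\times L'_i$. It has an arc between two pairs if there are arcs in both coordinates.

\begin{lemma}\label{lem:product}
The product of a $\delta$-mixing graph and a $\delta'$-mixing graph is $(\delta+\delta')$-mixing.
\end{lemma}
\begin{proof}
Let $A$ and $B$ have density at least $\delta+\delta'$ in consecutive layers. For each of these sets, the first coordinates whose fiber has density at least $\delta'$ form a set of density at least $\delta$. So there is an arc between two such first coordinates, and then an arc between their fibers.
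\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
It suffices to treat $r=1$ and layers of arbitrary sizes. Indeed, the $r$-th power of a $(1,\delta/(2r))$-split graph is $(r,\delta)$-split, and the $r$-th power of a $\delta/(2r)$-mixing graph is $\delta$-mixing. Copying vertices makes the layers equal.

{\em Parameters.} Apply Lemma~\ref{lem:cover} with $\eta=\delta/(10k)$ to obtain $h,\ell_0,\tau$. Choose an integer $t$ with $(1-\delta/2)^t\le\delta/4$. Put $h_1=1$, $h_{i+1}=th_i+h$, and $\gamma=\delta/(4h_k)$. Apply Theorem~\ref{thm:ks} with $\tau/2$, $\gamma$, and an arbitrary $\epsilon>0$.

We normalize the resulting graph. Let $M_0=\lceil1/\beta\rceil$, and replace each point by $M_0$ copies. Then add new points adjacent to all hubs, multiplying $|V|$ by $M/M_0$, where $M$ is a large constant multiple of $M_0$. In the YES case, some set $S$ of density exactly $1/M$ now has $|\Gamma(S)|\le\gamma|U|$. In the NO case, every set of density at least $\tau/M$ has at least $|U|/2$ neighbors.

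Put $\ell_1=\lceil M\ln2\rceil$ and $\ell_{i+1}=\ell_i+\lceil\eta\ell_i\rceil$. As $M\to\infty$, the ratio $\ell_i/M$ tends to $(1+\eta)^{i-1}\ln2\le\ln2+\delta/8$. So we can choose $M$ such that, for all $i\le k$,
\begin{equation}\label{eq:ell}
\ell_0\le\ell_i\le M\qquad\text{and}\qquad \tfrac12(1-\delta/2)\le(1-1/M)^{\ell_i}\le\tfrac12 .
\end{equation}

{\em The graph.} Let $L_i=V^{\ell_i}\times U^{h_i}$. There is an arc from $(X,H)\in L_i$ to $(X',H')\in L_{i+1}$ if every entry of $H$ occurs in $H'$, and every entry of $X$ occurs in $X'$ or lies in $\Gamma(H')$.

{\em YES case.} Set $\theta(X,H)=1$ if $X$ has an entry in $S$ or $H$ has an entry in $\Gamma(S)$. Otherwise set $\theta(X,H)=0$. If a point of $S$ lies in $\Gamma(H')$, then $H'$ has an entry in $\Gamma(S)$. Hence $\theta$ never decreases along an arc. By (\ref{eq:ell}) and $\gamma h_i\le\delta/4$, the label $0$ has density between $(1-\delta)/2$ and $1/2$ in each layer. So the graph is $(1,\delta)$-split.

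{\em NO case.} Let $A\subseteq L_i$ have density at least $\delta$. Call $H\in U^{h_i}$ {\em good} if $A_H=\{X:(X,H)\in A\}$ has density at least $\delta/2$. Good tuples have density at least $\delta/2$. Choose $(X',H')\in L_{i+1}$ uniformly, and view $H'$ as $t$ blocks of length $h_i$ followed by $h$ further hubs. With probability at least $1-\delta/4$, some block is good. Let $H$ be the first good block. It is independent of $X'$ and of the last $h$ hubs. Lemma~\ref{lem:cover}, applied to $B=A_H$, gives an arc from $A$ to $(X',H')$ with probability at least $1-\eta$. So the vertices of $L_{i+1}$ with no arc from $A$ have density at most $\delta/4+\eta<\delta$, and the graph is $\delta$-mixing.

For fixed $\epsilon$, all tuple lengths are constants, so the whole reduction takes time $2^{O(n^\epsilon)}$. A polynomial-time distinguisher would therefore decide SAT in this time for every $\epsilon>0$.
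\end{proof}

\head{Remark.}
The same proof shows that the $k$-partite hypothesis of~\cite{BN} follows from its case $k=2$, which holds under the conjecture of~\cite{BK}. In that case it is NP-hard to distinguish a $\delta$-mixing bipartite graph from one in which a set of density at least $1/3$ has a neighborhood of density at most $2/3$. By Lemma~\ref{lem:product}, the $t$-th power gives the gap of Theorem~\ref{thm:ks}, with $\beta=3^{-t}$ and $\gamma=(2/3)^t$, when $\delta$ is small enough. Grouping consecutive classes then gives the ordered partitions required in~\cite{BN}. So, under the conjecture of~\cite{BK}, all our lower bounds are NP-hardness results.

\medskip
We use mixing through the following lemma. Regard the vertices as jobs and fix a schedule, with or without preemption. Let $d_i$ be the earliest time at which more than a $1-\delta$ fraction of $L_i$ is complete, and let $d_0=0$.

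\begin{lemma}\label{lem:time}
Let the graph be $\delta$-mixing and let $i<j$. Suppose that every job of $L_i$ precedes the jobs of $L_j$ reachable from it. Then less than a $\delta$ fraction of $L_j$ starts before $d_i$. In particular, if all arcs are precedence constraints, then more than a $1-2\delta$ fraction of each $L_i$ is processed entirely within $[d_{i-1},d_i]$.
\end{lemma}
\begin{proof}
The jobs of $L_i$ that complete at time $d_i$ or later have density at least $\delta$. Applying mixing layer by layer, we see that they reach more than a $1-\delta$ fraction of $L_j$. None of the jobs reached can start before $d_i$.
\end{proof}

\section{Lower Bound for Makespan}

We now complete the proof of Theorem~\ref{thm:gps}. Fix any $P>1/\rho(\F)$, and consider the planar set
\[
\mathcal K=\Big\{\Big(\frac{p(z)}{p(b)},\ \frac bz\cdot\frac{p(z)}{p(b)}\Big):\ p\in\F,\ z,b>0\Big\}.
\]
Its convex hull meets the open quadrant $\{(u,v):u<P,\ v<P\}$. Otherwise, a separating line would give $\lambda\in[0,1]$ with $\lambda u+(1-\lambda)v\ge P$ on $\mathcal K$, which contradicts (\ref{eq:rho}) with $a=z/b$. So there are finitely many {\em types} $(p_i,z_i,b_i,t_i)$, $1\le i\le\ell$, with $t_i>0$, such that the numbers $y_i=t_i\,p_i(z_i)/p_i(b_i)$ satisfy
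\begin{equation}\label{eq:types}
\sum_it_i\ge1,\qquad\sum_iy_i<P,\qquad\sum_i\frac{b_i}{z_i}\,y_i<P .
\end{equation}
By continuity, we may assume that $z_i$ and $s_i=t_i\,p_i(z_i)$ are rational.

Take a graph from Theorem~\ref{thm:layers} with $k=R\ell$ layers of size $N$, where $R$ is a large constant. Divide the layers into $R$ consecutive rounds, each with one layer of each of the types $1,\dots,\ell$ in order. Let $m$ be a constant multiple of $N$ such that every $m/z_i$ is also a multiple of $N$. Copy vertices so that a layer of type $i$ has $m/z_i$ jobs, and give these jobs size $s_i$ and processing function $p_i$. The arcs are the precedence constraints. Only finitely many fixed functions occur, so their encoding does not matter.

\medskip\noindent
{\bf Case 1: the graph is $(r,\delta)$-split.}
Let $Q=2^r$. Class $q$ begins round $a\in\{0,\dots,R-1\}$ at time $(a+q/Q)P$ and runs the layers of that round one after another. Each job of type $i$ gets $b_i$ machines and takes time $y_i$. A round takes less than $P$, and a class never runs ahead of a class with a smaller index. So the precedence constraints hold.

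The starting times of the rounds are distinct multiples of $P/Q$. At any moment, therefore, at most $Qy_i/P+1$ classes are working on type $i$. Each of them uses at most $(1+\delta)mb_i/(z_iQ)$ machines. The total is at most
\[
(1+\delta)\,m\sum_i\frac{b_i}{z_i}\Big(\frac{y_i}{P}+\frac1Q\Big).
\]
By (\ref{eq:types}), this is at most $m$ when $r$ is large and $\delta$ is small. The makespan is at most $(R+1)P$.

\medskip\noindent
{\bf Case 2: the graph is $\delta$-mixing.}
Consider a layer $L_j$ of type $i$. By Lemma~\ref{lem:time}, some $n'\ge(1-2\delta)m/z_i$ of its jobs are processed entirely within an interval of length $\Delta=d_j-d_{j-1}$. Averaged over these jobs and this interval, the allocation is at most $m/n'$. Jensen's inequality and concavity give
\[
t_i\,p_i(z_i)=s_i\le\Delta\,p_i\Big(\frac{z_i}{1-2\delta}\Big)\le\frac{\Delta\,p_i(z_i)}{1-2\delta}.
\]
Hence $\Delta\ge(1-2\delta)t_i$, and the makespan is at least $(1-2\delta)R$.

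\medskip
The ratio between the two cases is at least $(1-2\delta)R/((R+1)P)$, which can be made arbitrarily close to $\rho(\F)$. Together with Lemma~\ref{lem:gps}, this proves Theorem~\ref{thm:gps}.\qed

\section{Lower Bound for Completion Times}\label{sec:wc}

Fix an instance $I$ with $m$ machines and jobs $1,\dots,n$ in topological order. Let $x$ be an optimal LP solution, and let $\zeta>0$ be small. Take a graph from Theorem~\ref{thm:layers} with $n$ layers of size $N$. We build an instance $I'$ with $\lfloor(m+\zeta)N\rfloor$ machines. Each vertex of $L_j$ is a unit job of weight $w_j/N$. A job $u\in L_i$ precedes $v\in L_j$ if $i\prec j$ in $I$ and $v$ is reachable from $u$.

\medskip\noindent
{\bf Case 1: the graph is $(r,\delta)$-split.}
Let $Q=2^r$. Run the jobs of $L_j$ in class $q$ in slot $T_j(q/Q)$. The precedence constraints hold by (\ref{eq:alpha}), since $T_j$ is non-decreasing. At most $Qx_{jt}+1$ classes of $L_j$ use slot $t$. So every slot has at most $(1+\delta)(m+n/Q)N$ jobs, which is at most $(m+\zeta)N$ when $r$ is large and $\delta$ is small. Since $\frac1Q\sum_qT_j(q/Q)\le\bar C_j$, the cost is at most $(1+\delta)\LP(I)$.

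\medskip\noindent
{\bf Case 2: the graph is $\delta$-mixing.}
Take an optimal schedule for $I'$. The {\em window} of $j$ is the set of slots $t\le d_j$ with $t>d_i$ for all $i\prec j$. Any assignment of the jobs of $I$ to slots in their windows respects $\prec$. By Lemma~\ref{lem:time}, at least $(1-n\delta)N$ jobs of $L_j$ run in the window of $j$.

For $t$ in the window of $j$, let $z_{jt}$ be the fraction of $L_j$ that runs in slot $t$, multiplied by $m/(m+\zeta)$. For other $t$, let $z_{jt}=0$. Then
\[
\sum_jz_{jt}\le m,\qquad 1-n\delta-\zeta\le\sum_tz_{jt}\le1,\qquad\sum_{j,t}w_j\,t\,z_{jt}\le\OPT(I').
\]
The bipartite $b$-matching polytope is integral. So $z$ is the mean of a random partial assignment of jobs to slots in their windows, with at most $m$ jobs per slot. With probability at least $1-n(n\delta+\zeta)$ every job is assigned, and the assignment is then a feasible schedule for $I$. Hence
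\[
\OPT(I')\ge\big(1-n(n\delta+\zeta)\big)\OPT(I).
\]

\medskip
As $\zeta,\delta\to0$, the ratio between the two cases approaches $\OPT(I)/\LP(I)$. Since $I$ was arbitrary, approximation within $\rlp-\epsilon$ is hard. It remains to exhibit a gap larger than $2$. We prove the following lemma in Appendix~\ref{ap:gap}.

\begin{lemma}\label{lem:gap}
There is an instance $I$ consisting of groups of jobs $G_1,\dots,G_L$ of weight $0$, followed by one job of weight $1$, in which every job of a group precedes all jobs of later groups and the final job, and
\[
\sum_{i=1}^L\max\{1,|G_i|/m\}>2.09\,\LP(I).
\]
\end{lemma}

The left-hand side is a lower bound on $\OPT(I)$, so $\rlp>2.09$.

Finally, consider a preemptive schedule for the corresponding instance $I'$ in Case~2. Let $D_i=\max_{j\in G_i}d_j$ and $D_0=0$. For each $j\in G_i$, at least $(1-n\delta)N$ jobs of $L_j$ are processed entirely within $[D_{i-1},D_i]$. Thus
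\[
D_i-D_{i-1}\ge\max\Big\{1,\frac{(1-n\delta)|G_i|}{m+\zeta}\Big\}.
\]
At least a $1-n\delta$ fraction of the weighted jobs complete after $D_L$. For small $\zeta$ and $\delta$, the cost therefore exceeds $2.09(1+\delta)\LP(I)$. This completes the proof of Theorem~\ref{thm:wc}.\qed

\section{Lower Bound for Communication Delays}

We prove Theorem~\ref{thm:delay}. Let $\delta=\epsilon/4$. Choose $r$ with $(r+1)2^{-r}\le\epsilon/(4m)$, and choose an even $k\ge8rm/\epsilon$. Take a graph from Theorem~\ref{thm:layers} with $k$ layers of size $N$. Its $n=kN$ vertices are unit jobs, its arcs generate the precedence constraints, and the delay is $c=2N$.

\medskip\noindent
{\bf Case 1: the graph is $(r,\delta)$-split.}
Each class has at most $(1+\delta)2^{-r}n$ jobs. An arc between different classes strictly increases the Hamming weight of the label. We use phases $0,\dots,r$, with an idle period of length $c$ between consecutive phases. In phase $j$, we distribute the $\binom rj$ classes of weight $j$ evenly among the $m$ machines. Each class runs on a single machine in topological order. This schedule is feasible, and its length is at most
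\[
\sum_{j=0}^r\Big\lceil\frac1m\binom rj\Big\rceil\frac{(1+\delta)n}{2^r}+rc
\ \le\ (1+\delta)\Big(\frac nm+\frac{(r+1)n}{2^r}\Big)+\frac{2rn}{k}
\ \le\ (1+\epsilon)\frac nm .
\]

\medskip\noindent
{\bf Case 2: the graph is $\delta$-mixing.}
Fix a schedule on any number of machines. We claim that
\[
d_{i+1}-d_{i-1}\ge2(1-4\delta)N\qquad\text{for } 1\le i<k .
\]
Summing over odd $i$ then shows that the makespan is at least $(1-\epsilon)n$.

The claim is clear if $d_{i+1}-d_{i-1}\ge c$, so assume otherwise. Let $A\subseteq L_i$ be the jobs processed within $[d_{i-1},d_i]$, and let $B\subseteq L_{i+1}$ be those processed within $[d_i,d_{i+1}]$. By Lemma~\ref{lem:time}, both sets have more than $(1-2\delta)N\ge2\delta N$ jobs. There is no time for communication, so every arc from $A$ to $B$ has both ends on one machine. By mixing, if a set of machines holds at least $\delta N$ jobs of $A$, then the remaining machines hold fewer than $\delta N$ jobs of $B$.

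Number the machines, and let $\mu$ be the first index such that machines $1,\dots,\mu$ hold at least $\delta N$ jobs of $A$. The machines from $\mu$ onward also hold at least $\delta N$ jobs of $A$. So the machines after $\mu$ hold fewer than $\delta N$ jobs of $B$, and so do the machines before $\mu$. Machine $\mu$ therefore runs more than $(1-4\delta)N$ jobs of $B$, which gives $d_{i+1}-d_i\ge(1-4\delta)N$. Exchanging the roles of $A$ and $B$ gives the same bound for $d_i-d_{i-1}$. This proves the claim and the theorem.\qed

\appendix

\section{Integrality Gap Instance}\label{ap:gap}

We prove Lemma~\ref{lem:gap}. Informally, the instance has a first stage of duration $1$ with load $2$ spread evenly over it, followed by a burst of load $3$. A real schedule cannot overlap the load with the waiting, so it takes time $6$. The LP mixes schedules that start the first stage at a random time $S$ and run the burst at a random time $C\ge S+1$.

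\head{The distribution.}
With probability $1/2$, let $S=0$. The contribution of this event to the density of $C$ is
\[
\tfrac13\ \text{ on }[1,1.7],\qquad\qquad \tfrac13-\tfrac2{15}(t-1.7)\ \text{ on }[1.7,2.7],
\]
which has total mass $1/2$. With the remaining probability, let $S$ be uniform on $[1.7,4.2]$ and let $C=S+1$. This event contributes density $1/5$ to both variables. If $f$ is the density of $C$, then
\begin{equation}\label{eq:load}
2\Pr[t-1<S\le t]+3f(t)\le1\qquad\text{for almost every } t\ge0 .
\end{equation}
Indeed, the left-hand side equals $1$ on each of $(0,1)$, $(1,1.7)$ and $(1.7,2.7)$, and it is at most $2/5+3/5$ afterwards. Direct integration gives
\[
\E\,C=\frac13\Big(\frac{2.7^2-1}{2}-\frac25\Big(\frac{1.7}2+\frac13\Big)\Big)+\frac{3.95}{2}=\frac{2579}{900}.
\]

\head{The instance.}
Let $K$ be a large integer and let $m=K+2$. Repeat the following pattern $K$ times: one group of $2K^2$ jobs, then $K-1$ groups of one job each. Append a group of $3K^3$ jobs, and then the job of weight $1$. As $K\to\infty$,
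\[
\sum_i\max\{1,|G_i|/m\}=\frac{5K^3}{K+2}+K(K-1)=(6-o(1))K^2 .
\]

\head{The LP solution.}
Let $\sigma=\lfloor KS\rfloor$ and $\varphi=\lfloor KC\rfloor\ge\sigma+K$. Let $u$ be independent and uniform in $\{1,\dots,K\}$. For $a=0,\dots,K-1$, put the large group of repetition $a$ in slot $(\sigma+a)K+u$, and put its $K-1$ single jobs in the next $K-1$ slots. Put the group of $3K^3$ jobs in slot $\varphi K+u$, and put the weighted job in the next slot. Every outcome respects the precedence constraints and uses $O(K^2)$ slots, which is fewer than $n$. So the probabilities $x_{jt}$ that job $j$ is in slot $t$ satisfy (\ref{lp1}) and (\ref{lp3}).

To check (\ref{lp2}), consider a slot in $\{iK+1,\dots,iK+K\}$. Each outcome puts at most one single job in it. Its expected load is therefore at most
\begin{equation}\label{eq:slot}
K\big(2\Pr[i-K<\sigma\le i]+3K\Pr[\varphi=i]\big)+1 .
\end{equation}
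Let $t\in[i/K,(i+1)/K)$. The event $i-K<\sigma\le i$ implies that $t-1<S\le t$ or $t<S<(i+1)/K$. The second alternative has probability at most $1/(5K)$. Also, $K\Pr[\varphi=i]$ is the average of $f(t)$ over this range of $t$. Averaging (\ref{eq:load}) over the same range bounds (\ref{eq:slot}) by $K(1+2/(5K))+1\le m$.

The cost of this solution is at most $K\,\E\varphi+K+1\le(2579/900+o(1))K^2$. The ratio in Lemma~\ref{lem:gap} is thus at least $5400/2579-o(1)$, which exceeds $2.09$ for large $K$.\qed

\end{document}
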